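\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}

\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{ex}[de]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lem}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{claim}{Claim}

\begin{document}

\title{Super-approximation for perfect linear groups\\ in positive characteristic}
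\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finitely generated linear groups over a global function field of characteristic $p\geq 5$ yield expander graphs modulo all ideals: they are those whose Zariski closure has a perfect identity component. This settles the super-approximation conjecture for one-dimensional rings of such characteristic. No semisimplicity is assumed. We show, in every positive characteristic, that a spectral gap always lifts through the unipotent radical.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $R$ be a finitely generated integral domain. A finitely generated group $\Gamma\leq\GL_N(R)$ has \textbf{super-approximation} if the Cayley graphs of its images in $\GL_N(R/Q)$, for a fixed finite generating set, form a family of expanders as $Q$ ranges over all ideals of finite index. The inverse limit $\overline\Gamma$ of these images is the \textbf{congruence completion} of $\Gamma$. Our aim is to decide which groups have super-approximation when $R$ is a one-dimensional ring of characteristic $p$, such as $\Fp[t]$. We call $p$ \textbf{admissible} for a connected algebraic group $G$ unless the reductive quotient of $G$ has a simple factor of type $A_1$, $B_n$, $C_n$ or $F_4$ and $p=2$, or of type $G_2$ and $p=3$. Thus every $p\geq5$ is admissible for every $G$.

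\begin{theorem}\label{thm:main}
Let $R$ be a finitely generated integral domain of characteristic $p$ and Krull dimension one. Let $\Gamma\leq\GL_N(R)$ be finitely generated, and let $G$ be the identity component of its Zariski closure over an algebraic closure of the fraction field. Assume that $p\geq 5$, or more generally that $p$ is admissible for $G$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\Gamma$ has super-approximation.
\item Every open subgroup of $\overline\Gamma$ has finite abelianisation.
\item $G$ is perfect.
\item $G$ has no non-trivial character.
\end{enumerate}
\end{theorem}

For these rings, the equivalence of (i) and (ii) is the super-approximation conjecture of Longo and Salehi Golsefidy \cite[\S1.2]{LSG}. That (iii) implies (i) is Lubotzky's Conjecture~2.25 in \cite{Lu}. The latter implication fails over $\mathbf Z[i]$ by \cite[Example~5]{SGV}, so function fields behave better than number fields in this respect.

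Over $\mathbf Z$, expansion for perfect groups modulo square-free integers is due to Salehi Golsefidy and Varj\'u \cite{SGV}, building on \cite{BG,Va}. Arbitrary moduli were treated for $\SL_d$ by Bourgain and Varj\'u \cite{BV} and for simple groups by He and de Saxc\'e \cite{HS}. Much less has been available in characteristic $p$. After work of Bradford on $\SL_2$ \cite{Br}, Longo and Salehi Golsefidy \cite{LSG} treated absolutely simple simply connected groups with trace field $\Fp(t)$, for $p>5$. Their moduli are square-free, with irreducible factors whose degrees are distinct and have no small prime divisor. Becker and Breuillard \cite{BB} note that their method reaches primes of prime degree, or most primes, and they record the extension of \cite{SGV} to positive characteristic as an open problem. Theorem~\ref{thm:main} provides that extension, and for all moduli.

The passage from simple to perfect groups has a difficulty specific to characteristic $p$. We know of no algebraic description of the part of $\overline\Gamma$ that lies in the unipotent radical. The next result makes such a description unnecessary, and it has no restriction on $p$. The \textbf{semisimplification} of $\Gamma$ is its image in the direct sum of the composition factors of the given representation.

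\begin{theorem}\label{thm:radical}
Let $R$ be as above, of any characteristic $p>0$, and let $\Gamma\leq\GL_N(R)$ be finitely generated with connected Zariski closure. If the semisimplification of $\Gamma$ has super-approximation, then so does $\Gamma$.
\end{theorem}

Related results on extensions of finite groups, obtained by other methods, are due to Lindenstrauss and Varj\'u \cite{LV} and, building on work of Salehi Golsefidy and Srinivas, to Sabatini \cite{Sa}. Theorem~\ref{thm:main} shows in particular that thin groups expand whenever the groups containing them do.

\begin{cor}\label{cor:thin}
Let $R$ be as above with $p\geq5$, and let $\Gamma\leq\GL_N(R)$ have super-approximation. Then so does every finitely generated Zariski-dense subgroup $\Lambda\leq\Gamma$. The image of $\Lambda$ modulo an ideal $Q$ has diameter $O(\log|R/Q|)$.
\end{cor}

Our treatment of the semisimple quotient shares its first step with the strategy used by Caprace and Stulemeijer \cite{CS} to classify locally linear groups. They first identify a compact linear group with an algebraic one by means of Pink's theorem \cite{P98}. They then show that the locally normal subgroups are commensurable to the obvious ones. Finally, the triviality of quasi-centralisers lets this local information determine the ambient group. These three steps have analogues in a congruence quotient of order $p^{O(n)}$, reading ``finite index'' as ``index $p^{o(n)}$''. The analogues are Proposition~\ref{prop:pink}, Theorem~\ref{thm:subspace} and Lemma~\ref{lem:centraliser}. The ambient object is an approximate subgroup that \emph{contains the generators of $\Gamma$}. We extract it from a F\o lner set of minimal size, which spares us the usual estimates for escape from subgroups.

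Two cases of the conjecture in characteristic $p$ are not settled here: rings of dimension at least two, and the non-admissible types in characteristics $2$ and $3$.

\section{Approximate subgroups}

\subsection{Conventions and known results}\label{sec:conv}

Logarithms are in base $p$. Dimensions and degrees of divisors are taken over $\Fp$ unless another field is indicated. The group $\Gamma$ comes with a finite symmetric generating set $\Omega\ni1$. Implied constants depend on the fixed data, never on the modulus.

Several arguments concern a sequence of objects, whose index we suppress, together with a parameter $n\to\infty$. We pass to subsequences freely. A set or a number is then \textbf{small} if its size is at most $p^{o(n)}$.

If $\Gamma$ is dense in a profinite group $U$, we say that it has a \textbf{spectral gap} in $U$ if $L^2_0(U)$ has no almost invariant vectors. Equivalently, the Cayley graphs of the finite continuous quotients of $U$ are expanders. In that case every finite transitive $U$-set of size $N$ has diameter $O(\log 2N)$. A spectral gap passes to continuous quotients. It also passes from a subgroup of finite index, in its closure, to the whole group; see \cite[Lemma~3.3]{AE}.

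A ring as in Theorem~\ref{thm:main} has finite index in its normalisation. We may therefore assume that $R$ is the ring of $S$-integers of a global function field $F$, with $S$ finite and non-empty. Put $\deg Q=\dim R/Q$ and $\mathbf A=\widehat R\otimes_RF$. Then $\overline\Gamma$ is the closure of $\Gamma$ in $\GL_N(\mathbf A)$, and super-approximation means a spectral gap in $\overline\Gamma$. This makes sense for any finitely generated subgroup of $\GL_N(F)$ that is bounded outside $S$, such as the semisimplification. It is unaffected by a change of basis or a finite extension of $F$.

\begin{theorem}[{\cite[Theorem~1.1]{GGMT}}]\label{thm:PFR}
Let $Y$ be a finite non-empty subset of an $\Fp$-vector space with $|Y+Y|\leq K|Y|$. Then $Y$ is covered by $(2K)^{O(p^3)}$ cosets of a subspace of size at most $|Y|$.
\end{theorem}

\begin{theorem}\label{thm:Lie}
Let $L$ be the group of points of a simply connected absolutely simple group of bounded rank over a large enough finite field. For some $c>0$ depending only on the bound on the rank, the following hold.
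\begin{enumerate}[(i)]
\item Every generating set $T$ satisfies $|T^3|\geq c\min(|T|^{1+c},|L|)$.
\item Every non-trivial complex representation of $L$ has degree at least $|L|^c$.
\item The product of any three subsets of size greater than $|L|^{1-c/3}$ is $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), apply \cite{BGT} or \cite{PS} to $L/Z(L)$. For (ii) see \cite{LS}. Assertion (iii) follows from (ii) by \cite{Go}.
\end{proof}

\subsection{Two counting lemmas}

The first lemma is the homomorphism test of Blum, Luby and Rubinfeld; see \cite{BCLR}. Probabilities refer to independent uniform choices.

\begin{lem}\label{lem:BLR}
Let $\psi\colon H\to H'$ be a map of finite groups with $\psi(xy)=\psi(x)\psi(y)$ with probability at least $0.99$. There is a homomorphism $\varphi$ such that, for every $x$, we have $\psi(xy)=\varphi(x)\psi(y)$ for at least $98\%$ of the elements $y$.
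\end{lem}

\begin{proof}
Fix $x$. With probability at least $0.98$ we have both $\psi(xy)\psi(y^{-1}z)=\psi(xz)$ and $\psi(y)\psi(y^{-1}z)=\psi(z)$. In that case $\psi(xy)\psi(y)^{-1}=\psi(xz)\psi(z)^{-1}$. So this expression takes one value $\varphi(x)$ with probability at least $0.98$. Computing $\psi(xx'y)$ in two ways for a typical $y$ gives $\varphi(xx')=\varphi(x)\varphi(x')$.
\end{proof}

The second is a variant of arguments of Tao \cite[\S\S4--5]{Ta}.

\begin{lem}\label{lem:BSG}
Let $X,X',Y$ and $\Omega\ni1$ be subsets of a finite group, with $|X|=|X'|=D$ and $|Y|\leq KD$. Suppose that $x\Omega x'\subseteq Y$ for all but $\theta D^2$ pairs in $X\times X'$, where $\theta\leq1/6$. Put $K_1=6K^2$. There is $X_0\subseteq X$ with $|X_0|\geq(1-3\theta)D$ such that, for $0<\eta\leq1/(2K_1)$, the symmetric set
$$B=\{g : |X_0g\cap X_0|\geq\eta|X_0|\}$$
satisfies $|B|\geq D/(4K_1)$ and $|\Omega(B\Omega)^k|\leq K_1^{k+1}\eta^{-k}D$ for all $k$.
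\end{lem}

\begin{proof}
Let $X_0$ consist of those $x$ for which $x\Omega x'\subseteq Y$ for at least $2D/3$ elements $x'$. It has the stated size. For $x,y\in X_0$ and $\omega\in\Omega$, the identity $x\omega y^{-1}=(x\omega x')(yx')^{-1}$ gives at least $D/3$ representations as a quotient of two elements of $Y$. Hence $|X_0\Omega X_0^{-1}|\leq3K^2D\leq K_1|X_0|$.

By Cauchy--Schwarz, $\sum_g|X_0g\cap X_0|^2\geq|X_0|^3/K_1$. The terms with $g\notin B$ contribute at most $\eta|X_0|^3$, so $|B|\geq|X_0|/(2K_1)$.

Each $g_i\in B$ equals $a_i^{-1}b_i$ for at least $\eta|X_0|$ pairs in $X_0^2$. For a fixed $x\in X_0$ we have
$$x\,\omega_0g_1\omega_1\cdots g_k\omega_k\,x^{-1}=(x\omega_0a_1^{-1})(b_1\omega_1a_2^{-1})\cdots(b_k\omega_kx^{-1}).$$
Thus each element of $x\Omega(B\Omega)^kx^{-1}$ is the product of at least $(\eta|X_0|)^k$ distinct tuples in $(X_0\Omega X_0^{-1})^{k+1}$. The upper bound follows.
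\end{proof}

\subsection{Products of quasi-simple groups}

We use Varj\'u's method of regular trees \cite{Va}. Since our sets contain generators, no hypothesis on subgroups is needed.

\begin{prop}\label{prop:product}
Let $L_1,\dots,L_m$ be as in Theorem~\ref{thm:Lie}. Let $\Omega\ni1$ be a subset of bounded size of $\prod L_i$ whose projections generate each $L_i$. Let $A\supseteq\Omega$ satisfy $|A^3|\leq K|A|$. There is a set of indices $I$ such that $A^3$ projects onto $\prod_{i\in I}L_i$ and
$$\log|A|\leq\sum_{i\in I}\log|L_i|+O(E),\qquad\text{where } E=\log K+\sum_{i=1}^m(1+\log\log|L_i|).$$
\end{prop}

\begin{proof}
View $A$ as a rooted tree whose vertices of depth $i$ are its projections to $L_1\times\dots\times L_i$. Prune it from the leaves upwards by dyadic pigeonholing. This yields $A'\subseteq A$ in which every vertex of depth $i-1$ has the same number $D_i$ of children, and $\log|A|\leq\log|A'|+O(E)$.

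Let $x,y$ be independent and uniform in $A'$, and let $\mathrm H$ denote entropy. For $\omega\in\Omega$ the chain rule gives
$$\sum_i\mathrm H(x_i\omega_iy_i\mid x_{<i},y_{<i})\leq\mathrm H(x\omega y)\leq\log|A^3|\leq\sum_i\log D_i+O(E).$$
Given the earlier coordinates, $x_i$ and $y_i$ are independent and uniform on sets of size $D_i$. So for each $i$ we can choose such a pair of sets, with uniform variables $u,v$, in such a way that the numbers $k_i=\sum_\omega(\mathrm H(u\omega_iv)-\log D_i)$ satisfy $\sum k_i=O(E)$.

The law of $u\omega_iv$ is bounded by $1/D_i$. By Markov's inequality, with probability at least $1-1/(6|\Omega|)$ this variable takes a value of mass at least $p^{-6|\Omega|(k_i+1)}/D_i$. Apply Lemma~\ref{lem:BSG}, with $Y$ the set of all such values for all $\omega$, and with the largest permitted $\eta$. The union $T$ of $B$ and the projection of $\Omega$ generates $L_i$, and both $\log|T|$ and $\log|T^3|$ equal $\log D_i+O(k_i+1)$. Theorem~\ref{thm:Lie}(i) now gives
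$$\min\bigl(\log D_i,\ \log(|L_i|/D_i)\bigr)=O(k_i+1).$$

Let $I=\{i: D_i>|L_i|^{1-c/3}\}$. For $i\notin I$ we get $\log D_i=O(k_i+1)$, which proves the inequality. Finally, choose three elements of $A'$ one coordinate at a time. By Theorem~\ref{thm:Lie}(iii), their product can be prescribed at every $i\in I$.
\end{proof}

\section{Commensurated subspaces}

For subspaces of a finite-dimensional vector space, put $d(V,W)=\dim(V+W)-\dim(V\cap W)$. This is a metric. The function $W\mapsto\dim(V+W)$ is submodular and $W\mapsto\dim(V\cap W)$ is supermodular. Recall that the minimisers of a submodular function are closed under sums, so there is a largest one.

\subsection{Uniform commensuration}

The following is a linear form of the Bergman--Lenstra theorem \cite{BL}; compare \cite{KP}.

\begin{lem}\label{lem:BL}
Let a finite group $H$ act linearly on a finite-dimensional space, and suppose that $d(V,gV)\leq r$ for all $g\in H$. Then there is an invariant subspace $W$ with $d(V,W)\leq r$.
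\end{lem}

\begin{proof}
The average over $g$ of $d(gV,W)$ is an $H$-invariant submodular function of $W$, with value at most $r$ at $V$. Its largest minimiser $W$ is invariant, and its value there is $d(V,W)$.
\end{proof}

\subsection{Commensuration by elements of bounded height}

Let $R$ be the ring of $S$-integers of $F$, and let $D_S=\sum_{v\in S}v$. Write $\cL(E)$ for the Riemann--Roch space of a divisor $E$, and put $\cL_h=\cL(hD_S)$. Then $\dim\cL_h=h\deg D_S+O(1)$, and $\dim R/yR\leq h\deg D_S$ for $0\neq y\in\cL_h$.

Let $M$ be a finite cyclic $R$-module and $V\leq M$ an $\Fp$-subspace. For $x\in R$ put $|x|_V=\dim(V+xV)/V$. Both $|x+y|_V$ and $|xy|_V$ are at most $|x|_V+|y|_V$. Moreover
\begin{equation}\label{eq:div}
|x|_V\leq|xy|_V+|y|_V+h\deg D_S\qquad(0\neq y\in\cL_h).
\end{equation}
Indeed, the kernel of $y$ on $M$ has the size of $M/yM$. So $V\cap yV$ has codimension at most $|y|_V+h\deg D_S$ in $V$, and $x$ maps it into $xyV$.

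\begin{theorem}\label{thm:subspace}
There is a finite set $\Sigma\subset R$ such that for each $c>0$ there is $C$ with the following property. Let $h\geq C$ and $\cA\subseteq\cL_h$ with $|\cA|\geq p^{ch}$. If $|x|_V\leq h/C$ for all $x\in\cA\cup\Sigma$, then $d(V,M')\leq Ch$ for some $R$-submodule $M'$ of $M$.
\end{theorem}

\begin{proof}
Choose $t\in R$ with polar divisor $eD_S$ for some $e\geq 1$. For each $v\in S$ choose a non-constant $t_v$ whose only pole is $v$. The ring $R^v$ of functions regular outside $v$ is a finite $\Fp[t_v]$-module. Let $\Sigma=\cL_{h_0}$, where $h_0$ is so large that $\Sigma$ surjects onto $R/tR$, contains $t$, and contains generators of each of these modules. Implied constants below may depend on $c$ but not on $C$.

\emph{Step 1: $|x|_V=O(h)$ for all $x\in\cL_{2h}$.} This is a pivot argument in the style of \cite{BKT}. For $k\geq h_0$, every element of $\cL_k$ has the form $t\xi+\sigma$ with $\sigma\in\Sigma$ and $\xi\in\cL_{k-e}$. So every element of $\cL_{2h}$ is reached from $0$ by steps $\xi\mapsto t\xi+\sigma$ that stay in $\cL_{2h}$.

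Put $Y_0=\cA$. Suppose that $Y_i\subseteq\cL_{2(i+1)h}$ has $|\cA|^{2^i}$ elements $y$, all with $|y|_V=O_i(h)$. Let $\Xi$ be the set of elements of $\cL_{2h}$ of the form $(y_1-y_2)/(y_3-y_4)$ with $y_1,\dots,y_4\in Y_i$ and $y_3\neq y_4$. Then $0\in\Xi$, and $|\xi|_V=O_i(h)$ on $\Xi$ by \eqref{eq:div}. If $\Xi=\cL_{2h}$, we are done. Otherwise some $\xi'=t\xi+\sigma$, with $\xi\in\Xi$, lies in $\cL_{2h}\setminus\Xi$. Then $Y_{i+1}=Y_i+\xi'Y_i$ has $|Y_i|^2$ elements and satisfies the inductive hypothesis. Since $2^ich\leq\dim\cL_{2(i+1)h}$, the process stops after $O(1)$ steps.

\emph{Step 2: compression.} Extend scalars to $\kappa=\overline{\mathbf F}_p$ and put $L=\cL_{2h}\otimes\kappa$. View its elements as linear maps $V_\kappa\to M_\kappa/V_\kappa$. Let $\rho_0=O(h)$ bound their rank at $\Fp$-points, and let $\rho_1$ be their maximal rank. A non-zero minor of size $\rho_1$ vanishes to order at least $\rho_1-\rho_0$ at every $\Fp$-point. The average order of vanishing of a non-zero polynomial of degree $\rho_1$ at these points is at most $\rho_1/p$, by \cite[Lemma~8]{DKSS}. Hence $\rho_1\leq2\rho_0$.

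Let $x_0\in L$ have rank $\rho_1$. Following Flanders \cite{Fl}, note that each $y\in L$ maps the kernel of $x_0$ into the image of $x_0$, since otherwise a generic $x_0+ay$ has larger rank. Therefore the submodular function
$$\beta(W)=\dim_\kappa(LW+V_\kappa)-\dim_\kappa(W\cap V_\kappa)\qquad(W\leq M_\kappa)$$
has minimum $\rho\leq2\rho_1=O(h)$. Its largest minimiser $W_0$ is Galois invariant. So $W_0\cap V_\kappa=(V_1)_\kappa$ for a subspace $V_1\leq V$, of codimension at most $\rho$.

\emph{Step 3: propagation.} By counting, some $u\in\cA$ has a pole of order at least $ch/(2\deg D_S)$ at some $v\in S$. Put $r=|u|_V\leq h/C$, and choose $a\in\kappa$ such that $\bar u=u+a$ is invertible on $M_\kappa$. Since $\bar u$ commutes with $L$, we have $\beta(\bar u^iW_0)\leq\rho+2ir$. Submodularity gives $\beta(W+W')\leq\beta(W)+\beta(W')-\rho$. Hence $\beta(\sum_{i\leq k}\bar u^iW_0)\leq\rho+k(k+1)r$. Putting $L_k=\sum_{i\leq k}u^i\cL_{2h}$, we deduce
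$$\dim L_kV_1\leq\dim V_1+2\rho+k(k+1)r.$$

For $E\geq2hD_S$ we have $\cL(E)\cap u\cL(E)=\cL(E-(u)_0)$. Riemann--Roch then gives $\cL(E)+u\cL(E)=\cL(E+(u)_\infty)$. Thus $L_k=\cL(2hD_S+k(u)_\infty)$. For a suitable $k=O(1)$, this space contains all polynomials in $t_v$ of degree at most $2\rho+h+1$. Take $C\geq k(k+1)$. The dimensions of the spaces $V_1+t_vV_1+\dots+t_v^iV_1$ cannot increase at each of the first $2\rho+h+1$ steps. So $V_2=\Fp[t_v]V_1$ lies in $L_kV_1$, and $d(V,V_2)=O(h)$.

Finally, $M'=R^vV_2$ is a sum of spaces $\sigma V_2$ with $\sigma\in\Sigma$, so $d(V,M')=O(h)$. It is an $R$-submodule, because $R^v$ surjects onto every finite quotient of $R$.
\end{proof}

\section{Congruence completions of semisimple groups}

\subsection{The algebra spanned by a linear group}

\begin{lem}\label{lem:algebra}
Let $\Lambda=\langle\Omega\rangle\leq\GL_d(F)$ be infinite and absolutely irreducible. Let $\cE$ and $\cE_h$ be the $\Fp$-spans of $\Lambda$ and $\Omega^h$.
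\begin{enumerate}[(i)]
\item The ring $\cE$ is prime. Its centre $Z\subseteq F$ is infinite and meets every non-zero ideal non-trivially. The fraction field $K$ of $Z$ contains the traces of $\Lambda$, and $K\cE$ is a $K$-form of $M_d(F)$.
\item For $h\geq 1$ we have $\dim\cE_h=O(h)$. If $z\in\cE_h$ is invertible in $M_d(F)$, then $\cE/\cE z$ and $\cE/z\cE$ have dimension $O(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Burnside's theorem $\cE$ spans $M_d(F)$, so it is a prime ring with a polynomial identity. The Posner--Rowen theorem \cite[\S1.7]{Ro} says that $K\cE$ is central simple and finite-dimensional over $K$. This gives (i).

The entries of $\cE_h$ lie in a Riemann--Roch space of dimension $O(h)$. Since $\cE_{(k-1)h}z\subseteq\cE_{kh}$, the image of $\cE_{kh}$ in $\cE/\cE z$ has dimension at most $\dim\cE_{kh}-\dim\cE_{(k-1)h}$. By linear growth, this is $O(h)$ for infinitely many $k$. The other side is symmetric.
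\end{proof}

\subsection{Pink's theorem}

\begin{theorem}\label{thm:pink}
Let $H_1,\dots,H_m$ be connected absolutely simple adjoint groups over a global function field $F_0$, with $p$ admissible. Let $\Lambda\leq\prod H_i(F_0)$ be finitely generated, with Zariski-dense projections. There are global fields $F_j$, absolutely simple adjoint $F_j$-groups $H'_j$, a surjection $i\mapsto j(i)$, embeddings $F_{j(i)}\to F_0$ and isomorphisms $H'_{j(i)}\times F_0\cong H_i$, such that $\Lambda\leq\prod H'_j(F_j)$ and the following holds.

Let $G_j$ be the universal cover of $H'_j$, and let $S_j$ be the set of places of $F_j$ where $\Lambda$ is unbounded. Then the preimage $\widetilde\Lambda$ of $\Lambda$ in $\prod G_j(F_j)$ has open closure in the product of the groups of points of the $G_j$ over the adeles away from $S_j$.
\end{theorem}

\begin{proof}
Take a minimal quasi-model \cite[Theorem~3.6]{P98} and apply \cite[Theorem~0.2]{P00}. Admissibility means that there are no non-standard isogenies, so the isogeny of the quasi-model is an isomorphism.
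\end{proof}

\begin{de}\label{def:pair}
An \textbf{algebraic pair} $(\cG,\Gamma)$ consists of the following data. The ring $R=\prod R_j$ is a finite product of rings of $S_j$-integers of global function fields $F_j$. The group scheme $\cG$ is smooth and affine over $R$. Its generic fibres $G_j$ are simply connected and absolutely simple, with $p$ admissible. The group $\Gamma\leq\cG(R)$ is finitely generated and dense in $U=\cG(\widehat R)$.
\end{de}

\begin{prop}\label{prop:pink}
Let $\Gamma_0\leq\GL_N(F_0)$ be finitely generated and bounded outside a finite set $S_0$. Suppose that its Zariski closure $G_0$ is connected and semisimple, with $p$ admissible. There are an algebraic pair and a continuous homomorphism $U\to\overline{\Gamma_0}$ mapping $\Gamma$ onto a subgroup of finite index of $\Gamma_0$.
\end{prop}

\begin{proof}
Enlarge $F_0$ so that $G_0$ splits, and apply Theorem~\ref{thm:pink} to the image $\Lambda$ of $\Gamma_0$ in the adjoint group. The cokernel of $G_j(F_j)\to H'_j(F_j)$ is abelian of finite exponent. So the image of $\widetilde\Lambda$ has finite index in $\Lambda$, and $\widetilde\Lambda$ is finitely generated. The universal covering $\prod_iG_{j(i)}\times F_0\to G_0$ maps $\widetilde\Lambda$ onto a group commensurable with $\Gamma_0$. Places outside $S_0$ lie above places outside the $S_j$, so this map extends continuously to the closure of $\widetilde\Lambda$.

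Choose a smooth affine model of the $G_j$ over $R$ \cite[\S7.1]{BLR}. After dilating it along the identity section \cite[\S3.2]{BLR}, we may assume that $\cG(\widehat R)$ lies in the closure of $\widetilde\Lambda$. Then $\widetilde\Lambda\cap\cG(\widehat R)$ is dense in $\cG(\widehat R)$ and has finite index in $\widetilde\Lambda$. Its subgroup of elements mapping into $\Gamma_0$ again has finite index, hence open closure. One further dilatation gives the required pair.
\end{proof}

\subsection{The local structure of an algebraic pair}\label{sec:local}

Fix an algebraic pair. Ideals $Q$ of $R$ will have finite index, and $P$ denotes a prime of one of the $R_j$. We write $\widehat R_P$ for the completion, $v_P$ for the valuation, and $|P|=|R/P|$. Let $\pi_Q\colon U\to G_Q=\cG(R/Q)$ be the reduction map, which is surjective. For $Q'\mid Q$, let $N(Q')$ be the kernel of $G_Q\to G_{Q'}$. It has order $p^{O(\deg Q/Q')}$.

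Let $\fl=\bigoplus\fl_j$ be the Lie algebra of $\cG$. If $Q'\mid Q\mid Q'^2$, then $N(Q')\cong\fl\otimes Q'/Q$ equivariantly. Put $\fg_j=\fl_j\otimes F_j$, and let $\fz_j$ be its centre. Admissibility has the following consequences; see \cite[Proposition~1.11]{P98}:
\begin{itemize}
\item no root is divisible by $p$ in the weight lattice, and $\fg_j$ is perfect;
\item $G_j$ fixes $\fz_j$ pointwise;
\item $\bar\fg_j=\fg_j/\fz_j$ is a non-trivial absolutely irreducible $G_j$-module.
\end{itemize}

\begin{lem}\label{lem:rankone}
Let $\Phi$ be a finite subset of $\Hom_{F_j}(\bar\fg_j,\fg_j)$. There is $0\neq f\in R_j$ such that each $f\varphi$ with $\varphi\in\Phi$, extended by zero on the other $\fg_i$, is induced by an element of the augmentation ideal $\mathfrak m$ of $\Fp[\Gamma]$.
\end{lem}

\begin{proof}
Let $\cE^{(j)}=\Fp[\Gamma]/\mathfrak a_j$ be the algebra spanned by $\Gamma$ on $\bar\fg_j$. Its centre $Z_j$ lies in $R_j$.

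We first check that the traces generate $F_j$. They generate a global subfield $K$. On a maximal torus, the function $\operatorname{tr}\Ad$ has differential $\sum_\alpha e^\alpha\, d\log\alpha\neq0$. So it maps each $\cG(\widehat R_P)$ onto a set with non-empty interior. Take a place $w$ of $K$ lying below no place of $S_j$. By density of $\Gamma$, the completion $K_w$ has non-empty interior in $F_j\otimes_KK_w$, whence $K=F_j$. By Lemma~\ref{lem:algebra}(i), the central localisation of $\cE^{(j)}$ is therefore $\End(\bar\fg_j)$.

Next, $\mathfrak a_i\not\subseteq\mathfrak a_j$ for $i\neq j$. Indeed, proper quotients of $\cE^{(i)}$ are finite by Lemma~\ref{lem:algebra}, so an inclusion would be an equality. It would yield an isomorphism $F_i\to F_j$ matching the traces on $\bar\fg_i$ and $\bar\fg_j$. The first trace modulo a prime would then determine the second modulo the corresponding prime. But for almost all primes these two functions are non-constant, and they are independent by density of $\Gamma$ in $U$.

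The ideal $\mathfrak m\prod_{i\neq j}(\mathfrak m\mathfrak a_i)$ kills $\fz_j$ and all $\fg_i$ with $i\neq j$. Its image in the prime ring $\cE^{(j)}$ is non-zero. Its image in $\Hom(\bar\fg_j,\fg_j)$, localised at $Z_j\setminus\{0\}$, is a right $\End(\bar\fg_j)$-module. It thus equals $\Hom(\bar\fg_j,W)$ for a $G_j$-stable subspace $W\not\subseteq\fz_j$. Then $W+\fz_j=\fg_j$, so $W\supseteq[\fg_j,W]=\fg_j$. Clearing denominators finishes the proof.
\end{proof}

For each $j$, fix generators $e_0,\dots,e_s$ of the $R_j$-module $\fl_j$, and a linear form $\lambda\colon\fl_j\to R_j$ vanishing on $\fl_j\cap\fz_j$, with $\lambda(e_0)=1$. They exist because $\fl_j/(\fl_j\cap\fz_j)$ is projective of rank at least two. Write $e_i\otimes\lambda$ for the map $y\mapsto\lambda(y)e_i$.

For $g\in G_Q$, let $\|g\|$ be the least value of $\deg Q/Q'$ over the divisors $Q'$ of $Q$ with $\Ad g\equiv1\pmod{Q'}$. The next lemma plays the role of the triviality of quasi-centralisers.

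\begin{lem}\label{lem:centraliser}
There is $m$ with the following property. Let $Q$ be an ideal of $R_j$, let $g\in G_Q$, and let $a\in\Omega^h$ have non-central image in $G_j$. If $\Ad g$ commutes modulo $Q$ with $\Ad(\omega a\omega^{-1})$ for all $\omega\in\Omega^m$, then $\|g\|=O(h)$.
\end{lem}

\begin{proof}
The $F_j$-algebras generated by the $\Ad(\omega a\omega^{-1})$, $\omega\in\Omega^k$, increase with $k$ until they are normalised by $\Gamma$. This happens for some $k\leq m=\max_j(\dim G_j)^2$. The normal closure of $a$ is Zariski dense in $G_j$. So the resulting algebra is the span of $\Ad(\Gamma)$, which contains the maps $e_i\otimes\lambda$ by Lemma~\ref{lem:rankone}.

This algebra is spanned by products of at most $m$ of its generators, and these products have coordinates in $\cL_{O(h)}$. By Cramer's rule, there is $0\neq\Delta\in\cL_{O(h)}$ such that $\Ad g$ commutes modulo $Q$ with all $\Delta e_i\otimes\lambda$. Evaluating at $e_0$ shows that $\Ad g$ is a scalar $\zeta$ modulo $Q'=Q/\gcd(Q,\Delta)$. Since $\Ad g$ is invertible and preserves brackets, $(\zeta-1)[\fl_j,\fl_j]\subseteq Q'\fl_j$. As $[\fl_j,\fl_j]$ has finite index in $\fl_j$, the result follows.
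\end{proof}

\begin{lem}\label{lem:commutator}
There are a finite set $\Omega_1\subset\Gamma$ and a non-zero-divisor $f\in R$ with the following properties. Let $g\in\cG(\widehat R_P)$ and $b=v_P(\Ad g-1)$.
\begin{enumerate}[(i)]
\item For $\omega\in\Omega$, the commutator $[g,\omega]$ is trivial modulo $P^{b-v_P(f)}$.
\item If $b>v_P(f)$, then $v_P(\Ad[g,\omega g\omega^{-1}]-1)\leq2b+v_P(f)$ for some $\omega\in\Omega_1$.
\end{enumerate}
\end{lem}

\begin{proof}
The morphism $g\mapsto[g,\omega]$ factors through the adjoint group, which is a closed subvariety of $\End(\fg_j)$. So the equations of the identity section pull back to polynomials over $F_j$ in the entries of $\Ad g-1$, without constant term. This gives (i).

For (ii), work first over an algebraic closure and let $Y\neq0$ be a derivation of $\fg_j$. By perfectness, $Y\fg_j\not\subseteq\fz_j$. The span of the conjugates $Y^\gamma=\Ad(\gamma)Y\Ad(\gamma)^{-1}$, $\gamma\in\Gamma$, contains all $[Y,\ad x]=\ad(Yx)$. By irreducibility it contains $\ad(\fg_j)$, which does not commute with $Y$. Hence, for some finite $\Omega_1$, the homogeneous polynomials
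$$\partial_{x,y}(Y)=Y[x,y]-[Yx,y]-[x,Yy],\qquad q_\omega(Y)=YY^\omega-Y^\omega Y$$
have no non-trivial common zero on $\End(\fg_j)$, where $x,y$ run over the $e_i$ and $\omega$ over $\Omega_1$. By the Nullstellensatz there is $f$ such that, for every $P$ and every primitive $Y\in\End(\fl\otimes\widehat R_P)$, one of them has valuation at most $v_P(f)$ at $Y$.

We may assume that $b$ is finite. Write $\Ad g=1+\varpi^bY$, with $\varpi$ a uniformiser. Then $\partial_{x,y}(Y)=\varpi^b[Yx,Yy]$ has valuation greater than $v_P(f)$. So some $q_\omega(Y)$ has valuation at most $v_P(f)$. The valuation in (ii) equals $2b+v_P(q_\omega(Y))$.
\end{proof}

\begin{lem}\label{lem:quasirandom}
There is $c>0$ such that every irreducible representation of $G_Q$ that factors through no proper divisor of $Q$ has degree at least $c\,p^{c\deg Q}$.
\end{lem}

\begin{proof}
The representation is a tensor product over the primes. It suffices to bound the degree below by $c_P|P|^{cm}$ when $Q=P^m$, with $c_P=1$ for almost all $P$. For $m=1$ use Theorem~\ref{thm:Lie}(ii).

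Let $m\geq2$ and $k=\lfloor m/2\rfloor$. The restriction to $N(P^{m-k})$ contains an orbit of characters, corresponding to the orbit of a surjective linear map $\xi\colon\fl\to R/P^k$. For almost all $P$, the reduction of $\xi$ modulo $P$ is not invariant, since it does not kill all the maps $fe_i\otimes\lambda$ of Lemma~\ref{lem:rankone}. So its orbit has at least $|P|^c$ elements, which settles $m\leq3$.

For $m\geq4$ put $i=\lfloor k/2\rfloor\geq m/8$. An element $x\in\fl\otimes P^{k-i}/P^k$ moves $\xi$ by $\xi\circ\ad x$, up to sign. Choose a non-zero-divisor $f$ with $f\fl\subseteq[\fl,\fl]$. Then the orbit has at least $|P|^{i-v_P(f)}$ elements.
\end{proof}

\section{Extensions by a unipotent radical}

This section does not use Pink's theorem, and $p$ is arbitrary. For an element $\chi$ of a $\Gamma$-module, let $\langle\chi\rangle$ be the submodule it generates. Let $Y_k(\chi)$ be the set of sums of at most $k$ elements of $\pm\Gamma\chi$.

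\subsection{Lifting a spectral gap}

\begin{prop}\label{prop:lift}
Let $\Gamma$ be dense in a profinite group $U$, and let $M$ be a closed abelian normal subgroup of exponent $p$. Assume that $\Gamma$ has a spectral gap in $U/M$. Assume also that, for some $k$ and every continuous homomorphism $0\neq\chi\colon M\to\Fp$, the set $Y_k(\chi)$ contains a non-zero submodule. Then $\Gamma$ has a spectral gap in $U$.
\end{prop}

\begin{proof}
Suppose not. Then a sequence of finite quotients carries unit vectors that are almost invariant under right translation by $\Omega$ and orthogonal to the constants. We keep the names $U$ and $M$ for these quotients. Decompose under left translation by $M$, and let $\zeta=e^{2\pi i/p}$. We obtain $\chi\neq0$ and an almost invariant unit vector $w$ with $w(mx)=\zeta^{\chi(m)}w(x)$.

The function $|w|$ lives on $U/M$, so it is within $o(1)$ of $1$. We may thus assume that $|w|=1$. Then $w^p$ is almost invariant and lives on $U/M$, so we may assume that it is within $o(1)$ of $1$. Rounding $w$ on coset representatives produces $\phi\colon U\to\Fp$ with
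$$\phi(mx)=\chi(m)+\phi(x),\qquad\delta(\phi):=\sum_{\omega\in\Omega}\mathbf P_x\bigl(\phi(x\omega)\neq\phi(x)\bigr)=o(1).$$
We call $\chi$ the character of $\phi$. The defect $\delta$ is subadditive and invariant under the left translations $(u\phi)(x)=\phi(u^{-1}x)$. By the gap in $U/M$, a function $\phi$ with character $0$ agrees with a constant outside a set of measure $O(\delta(\phi))$.

Let $D\subseteq Y_k(\chi)$ be a non-zero submodule. Every element of $D$ is the character of a function of defect $o(1)$, uniformly. Choose one such function for each element, taking the zero function for $0$, and add all constants. This gives a family $(\phi_a)_{a\in\widetilde D}$ of $p|D|$ functions. Any function of defect $o(1)$ with character in $D$ is within Hamming distance $o(1)$ of exactly one $\phi_a$ with the same character. Define $a+b$ and $ua$ by approximating $\phi_a+\phi_b$ and $u\phi_a$ in this way. By uniqueness, $\widetilde D$ becomes an $\Fp[U]$-module. If $\mathbf 1$ denotes the constant function $1$ and $\chi_a$ the character of $\phi_a$, then
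\begin{equation}\label{eq:Maction}
\phi_{a+\mathbf 1}=\phi_a+1,\qquad ma=a-\chi_a(m)\mathbf 1\quad(m\in M).
\end{equation}

By averaging, Lemma~\ref{lem:BLR} applies to the map $a\mapsto\phi_a(x)$ for all but a proportion $o(1)$ of the points $x$. It gives linear forms $\ell_x$ on $\widetilde D$, where $\ell_x(a)$ is the value taken by $\phi_{a+b}(x)-\phi_b(x)$ for $98\%$ of the $b$. In particular $\ell_x(\mathbf 1)=1$.

For all but a proportion $o(1)$ of the pairs $(u,x)$, we have $\phi_{ub}(ux)=\phi_b(x)$ for $90\%$ of the $b$, and hence $\ell_{ux}\circ u=\ell_x$. So $\ell_x\circ x$ is one and the same form $\ell$ for all but a proportion $o(1)$ of the $x$. In the same way $\ell_{x\omega}=\ell_x$ for most $x$, which gives $\ell\circ\omega=\ell$ for all $\omega\in\Omega$. Thus $\ell$ is $U$-invariant and $\ell(\mathbf 1)=1$. By \eqref{eq:Maction} all $\chi_a$ vanish, contradicting $D\neq0$.
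\end{proof}

\subsection{Sums of orbits}

\begin{prop}\label{prop:waring}
Let $W$ be an absolutely irreducible representation of $\Gamma$ over $F$ whose image has connected Zariski closure, and let $\cE$ be the $\Fp$-span of that image. Suppose that $\Gamma$ has a spectral gap in a profinite group $U$. There is $k$ such that, for every finite $\cE$-module on which the action of $\Gamma$ extends continuously to $U$, and every $\chi\neq0$ in it, $Y_k(\chi)$ contains a non-zero submodule.
\end{prop}

\begin{proof}
If $W$ is trivial, take $k=p$. Otherwise the image of $\Gamma$ is infinite, and subgroups of finite index fix no non-zero vector. Put $D=\langle\chi\rangle$ and $n=\dim D$. The assertion is trivial for bounded $n$, so we assume that $n$ is large.

\emph{Step 1: orbits are large.} Let $\psi$ lie in a module as in the statement, and put $N=|\Gamma\psi|$. The orbit has diameter $O(\log2N)$, so the stabiliser of $\psi$ is generated by words of that length. Among them are $a_1,\dots,a_d$, with $d=\dim_FW$, having no common non-zero fixed vector. Hence the polynomial $\det\sum x_i(a_i-1)$ is not identically zero on $\End(W)^d$. Fix a basis of $\End(W)$ inside $\cE$, and $d+1$ elements of the centre of $\cE$. The polynomial is non-zero at some point whose coordinates are among these elements. So $\psi$ is killed by some $z\in\cE_{O(\log2N)}$ that is invertible on $W$. Lemma~\ref{lem:algebra}(ii) gives a constant $C\geq1$ with
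\begin{equation}\label{eq:orbit}
|\langle\psi\rangle|\leq(2|\Gamma\psi|)^C.
\end{equation}

The same applies to the duals of these modules, with $W^*$ in place of $W$. Moreover, for any submodule $D_1\leq D$,
\begin{equation}\label{eq:count}
|\{\xi\in D_1^*:|\Gamma\xi|\leq N\}|\leq(2N)^{O(1)}.
\end{equation}
Indeed, each such $\xi$ is killed by the transpose of one of $(2N)^{O(1)}$ elements $z\in\cE_{O(\log 2N)}$ invertible on $W$. The kernel of that transpose has the size of the kernel of $z$ on $D_1$. This is at most $|D/zD|\leq|\cE/z\cE|$.

\emph{Step 2: a dense sumset.} Fix a small $\eta>0$. For some $k\leq2^{1/\eta}$, the set $Y=Y_k(\chi)$ satisfies $|Y+Y|\leq p^{\eta n}|Y|$. By Theorem~\ref{thm:PFR}, it is covered by $p^{O(\eta n)}$ cosets of a subspace $V$ with $|V|\leq|Y|$. Being invariant, $Y$ is covered by equally few cosets of each $\gamma V$. So $d(V,\gamma V)=O(\eta n)$. Lemma~\ref{lem:BL} gives a submodule $D_0$ with $d(V,D_0)=O(\eta n)$. The orbit of $\chi$ in $D/D_0$ has size $p^{O(\eta n)}$, so $\dim D/D_0=O(\eta n)$ by \eqref{eq:orbit}. Therefore $|Y|\geq p^{(1-O(\eta))n}$.

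\emph{Step 3: a submodule.} We localise to a heavy coset, in the spirit of \cite{BV}. Put $\delta=1/(2C)$. Let $D_1$ be minimal among the submodules having a coset that contains at least $|Y|\,[D:D_1]^{\delta-1}$ points of $Y$. Then $[D:D_1]^\delta\leq|D|/|Y|$, so $\dim D_1\geq n/2$ if $\eta$ is small enough. Let $\nu$ be the uniform measure on those points, translated into $D_1$. By minimality, $\nu$ gives mass at most $[D_1:D_2]^{\delta-1}$ to each coset of each submodule $D_2\leq D_1$. For $\xi\in D_1^*$, Parseval's identity on $D_1/\langle\xi\rangle^\perp$ and \eqref{eq:orbit} give
$$\sum_{\xi'\in\langle\xi\rangle}|\hat\nu(\xi')|^2\leq|\langle\xi\rangle|^\delta\leq(2|\Gamma\xi|)^{1/2}.$$

Let $\nu'$ be the average of the $\Gamma$-translates of $\nu*\check\nu$. It is supported on $Y-Y$, and $0\leq\hat\nu'(\xi)\leq\min(1,2|\Gamma\xi|^{-1/2})$. By \eqref{eq:count}, we have $\sum_\xi\hat\nu'(\xi)^{2k'}=O(1)$ for some $k'=O(1)$. So the support of $\nu'^{*k'}$ has density bounded below in $D_1$. This support is symmetric, invariant and contains $0$. A bounded number of sums therefore fills the submodule it generates. That submodule has bounded index in $D_1$, and so is non-zero.
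\end{proof}

\subsection{Removing the radical}

\begin{proof}[Proof of Theorem~\ref{thm:radical}]
After enlarging $F$, we may assume that all composition factors mentioned below are absolutely irreducible. Choose a composition series of $F^N$, and let $\fn$ be the algebra of endomorphisms that shift it strictly. Refine the filtration by powers of $\fn$ to a series $\fn=\fn_0\supset\dots\supset\fn_r=0$ of subspaces, stable under conjugation by $\Gamma$, with irreducible quotients $W_i=\fn_i/\fn_{i+1}$. The groups
$$U_i=\overline\Gamma\cap(1+\fn_i\otimes\mathbf A)$$
are closed and normal in $\overline\Gamma$. The quotient $\overline\Gamma/U_0$ is the congruence completion of the semisimplification, so $\Gamma$ has a spectral gap in it.

The group $M=U_i/U_{i+1}$ embeds equivariantly in $W_i\otimes\mathbf A$. It is thus abelian of exponent $p$ and centralised by $U_0$. Its continuous dual is a union of finite $\overline\Gamma/U_0$-modules, each of which is a module over the algebra spanned by $\Gamma$ on $W_i^*$. By Proposition~\ref{prop:waring}, the second hypothesis of Proposition~\ref{prop:lift} holds. So a spectral gap in $\overline\Gamma/U_i$ lifts to $\overline\Gamma/U_{i+1}$, and we conclude by induction.
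\end{proof}

\section{The spectral gap}

\subsection{Approximate subgroups containing the generators}

We return to an algebraic pair and to the notation of \S\ref{sec:local}. Let $Q=\prod P^{n_P}$ have degree at most $n$. There are only finitely many primes of each degree. Hence $Q$ has a small number of divisors, and $\sum_{P\mid Q}(1+\log\deg P)=o(n)$. For $0<\alpha\leq1$ put $Q^\alpha=\prod P^{\lceil\alpha n_P\rceil}$, and let $\rad Q=\prod_{P\mid Q}P$.

\begin{prop}\label{prop:approx}
Let $A\subseteq G_Q$ be a sequence of symmetric sets with the following properties.
\begin{enumerate}[(a)]
\item $A$ contains $\pi_Q(\Omega)$.
\item For each fixed $k$, the ratio $|A^k|/|A|$ is small.
\item For some $c>0$, for each $j$, and uniformly in $h\leq n$, the set $\Omega^{2h}\cap\pi_Q^{-1}(A)$ has at least $p^{ch-o(n)}$ images in $G_j(F_j)$.
\end{enumerate}
Then $|G_Q|/|A|$ is small.
\end{prop}

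\begin{proof}
We shall often use that, for $Q'\mid Q$,
\begin{equation}\label{eq:fibre}
|\pi_{Q'}(A^l)|\,|A^k\cap N(Q')|\leq|A^{k+l}|,\qquad|A|\leq|\pi_{Q'}(A)|\,|A^2\cap N(Q')|.
\end{equation}
In particular, the hypotheses pass to $\pi_{Q'}(A)$. Put $\Delta(Q')=\log(|G_{Q'}|/|\pi_{Q'}(A)|)$, and suppose that $\Delta(Q)\geq2\theta n$ for a fixed $\theta>0$. Replace $Q$ by a divisor maximising $\Delta(Q')-\theta\deg Q'$. Then $\Delta(Q)\geq\theta n$, and $\Delta(Q)-\Delta(Q')\geq\theta\deg Q/Q'$ for all $Q'\mid Q$. By \eqref{eq:fibre}, for each fixed $k$,
\begin{equation}\label{eq:deficient}
|A^k\cap N(Q')|\leq|N(Q')|\,p^{-\theta\deg(Q/Q')+o(n)}.
\end{equation}

Call a divisor $Q'$ \textbf{separating} if the set $\Ad(A^k\cap N(Q'))$, taken modulo $Q$, is small for each fixed $k$. For any two divisors we have
\begin{equation}\label{eq:sep}
|\Ad(A^k\cap N(Q'))|\leq|\pi_{Q''}(A^k\cap N(Q'))|\,|\Ad(A^{2k}\cap N(Q''))|.
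\end{equation}
The first factor on the right is at most $p^{O(\deg Q''/\gcd(Q',Q''))}$.

\begin{claim}\label{cl:sep}
$Q'$ is separating if and only if, for each fixed $k$, we have $\|g\|=o(n)$ uniformly on $A^k\cap N(Q')$.
\end{claim}

There are at most $p^{O(s)+o(n)}$ values of $\Ad g$ with $\|g\|\leq s$, which gives one direction. Conversely, let $Q'$ be separating, let $g\in A^k\cap N(Q')$, and fix $j$. Take $m$ from Lemma~\ref{lem:centraliser}. As $a$ ranges over $A$, the tuple $(\Ad(a^{-1}\omega^{-1}g\omega a))_{\omega\in\Omega^m}$ takes a small number of values. By (c), for a suitable $h=o(n)$, two elements $\gamma_1,\gamma_2\in\Omega^{2h}$ give the same tuple while $\gamma_1\gamma_2^{-1}$ is non-central in $G_j$. Lemma~\ref{lem:centraliser}, applied to $\gamma_1\gamma_2^{-1}$, shows that the $j$-th component contributes $o(n)$ to $\|g\|$.

\begin{claim}\label{cl:half}
$Q^{1/2}$ is separating.
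\end{claim}

Identify $N(Q^{1/2})$ with $\bigoplus_j\fl_j\otimes M_j$, where $M_j$ is the $j$-th component of $Q^{1/2}/Q$, a cyclic $R_j$-module. Put $X_k=A^k\cap N(Q^{1/2})$. By \eqref{eq:fibre}, the ratio $|X_k+X_2|/|X_2|$ is small. So $X_k$ is covered by a small number of translates of $X_4$, by Ruzsa's covering lemma.

Fix $j$, and let $Z_k=\lambda(X_k)\subseteq M_j$, where $\lambda$ is extended by zero on the other components. Then $|Z_k|/|Z_4|$ is small. Theorem~\ref{thm:PFR}, applied to $Z_4$, yields a subspace $V\leq M_j$ such that each $Z_k$ is covered by a small number of cosets of $V$, and $|V|/|Z_8\cap V|$ is small. It follows that
\begin{equation}\label{eq:almost}
xZ_8\subseteq Z_k\text{ for a fixed }k\quad\Longrightarrow\quad|x|_V=o(n),\text{ uniformly in }x\in R_j.
\end{equation}
Indeed, the linear map $V\to M_j/V$ induced by $x$ takes a small number of values on $Z_8\cap V$, so its kernel has small index.

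By (a), a fixed element of $\Fp[\Gamma]$ maps each $X_k$ into some $X_{k'}$. Let $x\in R_j$ be fixed. Apply Lemma~\ref{lem:rankone} to $e_0\otimes\lambda$ and $xe_0\otimes\lambda$. By \eqref{eq:almost}, both $|f|_V$ and $|fx|_V$ are $o(n)$, so $|x|_V=o(n)$ by \eqref{eq:div}.

Now apply Lemma~\ref{lem:rankone} to the maps $e_i\otimes\lambda$, obtaining a new $f$. Fix $m'$ such that the forms $\lambda\circ\Ad\omega$, $\omega\in\Omega^{m'}$, span $\bar\fg_j^*$. Let $\cA$ be the set of all elements
$$f\lambda(\Ad(\omega a)e_i),\qquad\omega\in\Omega^{m'},\quad a\in\Omega^{2h}\cap\pi_Q^{-1}(A),\quad0\leq i\leq s.$$
Such an element $x$ satisfies $x\lambda(y)=\lambda\bigl(\Ad(\omega a)(fe_i\otimes\lambda)(y)\bigr)$, so $|x|_V=o(n)$ by \eqref{eq:almost}. These elements lie in $\cL_{O(h)}$. A bounded number of them determines the image of $a$ in $G_j(F_j)$ up to the centre. Choose $h=o(n)$ dominating all the error terms. Then (c) gives $|\cA|\geq p^{c'h}$ for a constant $c'>0$. By Theorem~\ref{thm:subspace}, there is a submodule $M'\leq M_j$ with $d(V,M')=o(n)$. In particular $|M'|/|Z_{16}\cap M'|$ is small.

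For some fixed $k$, all the sums $\sum_ife_i\otimes z_i$ with $z_i\in Z_{16}\cap M'$ lie in $X_k$. They make up a proportion $p^{-o(n)}$ of $\fl_j\otimes M'$. This group is $N(Q')$ for a divisor $Q'$ with $\deg Q/Q'=\dim M'$. So \eqref{eq:deficient} forces $\dim M'=o(n)$. Hence $V$ and all the $Z_k$ are small.

The sets $\lambda(\Ad(\omega)X_k)$, $\omega\in\Omega^{m'}$, are then small as well. So $X_k$ has small image in $\fl_j/(\fl_j\cap\fz_j)\otimes M_j$ for every $j$. These images determine the adjoint action, which proves the claim.

\begin{claim}\label{cl:rad}
$\rad Q$ is separating.
\end{claim}

Let $\alpha=2^{-i}$ with $i\geq2$, and suppose that $Q^{2\alpha}$ is separating. We show that $Q^\alpha$ is too. Let $g\in A^k\cap N(Q^\alpha)$. Lift it to $U$ and put $b_P=v_P(\Ad g-1)\geq\alpha n_P$. Take $\Omega_1$ and $f$ from Lemma~\ref{lem:commutator}.

The commutators $[g,\omega g\omega^{-1}]$, $\omega\in\Omega_1$, lie in $N(Q^{2\alpha})$ and in a bounded power of $A$. By Claim~\ref{cl:sep}, their adjoint actions are all trivial modulo a divisor $\prod P^{m_P}$ of $Q$ with $\sum(n_P-m_P)\deg P=o(n)$. We have
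$$m_P\leq2b_P+v_P(f)/\alpha.$$
This follows from Lemma~\ref{lem:commutator}(ii) if $b_P>v_P(f)$, and from $n_P\leq b_P/\alpha$ otherwise. Consequently
$$\lceil n_P/2\rceil\leq b_P+(n_P-m_P)+v_P(f)/\alpha.$$

By Lemma~\ref{lem:commutator}(i), the commutators $[g,\omega]$, $\omega\in\Omega$, therefore lie in $N(Q')$ for a divisor $Q'$ of $Q^{1/2}$ with $\deg Q^{1/2}/Q'=o(n)$. This divisor is separating, by Claim~\ref{cl:half} and \eqref{eq:sep}. So $\Ad g$ commutes with $\Ad\Gamma$ modulo a divisor $Q''$ with $\deg Q/Q''=o(n)$. Lemma~\ref{lem:centraliser}, applied with a fixed $a$ in each component, gives $\|g\|=o(n)$.

By induction, $Q^\alpha$ is separating for each fixed $\alpha=2^{-i}$. Since $\deg(Q^\alpha/\rad Q)\leq\alpha n$, inequality \eqref{eq:sep} gives $|\Ad(A^k\cap N(\rad Q))|\leq p^{O(\alpha n)+o(n)}$. As $\alpha$ is arbitrary, the claim follows.

\begin{claim}\label{cl:sqfree}
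There is a square-free separating divisor $Q_1$ with $\pi_{Q_1}(A^3)=G_{Q_1}$.
\end{claim}

For all but finitely many $P$, the group $G_P$ is as in Theorem~\ref{thm:Lie}. Apply Proposition~\ref{prop:product} to the product of these groups over the primes dividing $Q$. We get $Q_1$ with $\pi_{Q_1}(A^3)=G_{Q_1}$, such that $|\pi_{\rad Q}(A)|/|G_{Q_1}|$ is small. By \eqref{eq:fibre}, applied modulo $\rad Q$, the set $\pi_{\rad Q}(A^k\cap N(Q_1))$ is small. Now use \eqref{eq:sep} and Claim~\ref{cl:rad}.

\begin{claim}\label{cl:end}
$\deg Q/Q_1=o(n)$.
\end{claim}

We use approximate homomorphisms in the manner of Farah \cite{Fa} and Varj\'u \cite{Va}. Choose a section $\sigma\colon G_{Q_1}\to A^3$. For $x,y\in G_{Q_1}$ and $\omega\in\Omega$, the elements
$$\sigma(xy)^{-1}\sigma(x)\sigma(y)\qquad\text{and}\qquad\sigma(\omega y)^{-1}\omega\sigma(y)$$
lie in $A^9\cap N(Q_1)$. By Claim~\ref{cl:sep}, each has $\|\cdot\|=o(n)$.

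Give each pair $(P,m)$ with $1\leq m\leq n_P$ the weight $\deg P$. Call it \emph{good} if each of these $1+|\Omega|$ expressions has trivial adjoint action modulo $P^m$ with probability at least $0.99$. By averaging, the good pairs have total weight $\deg Q-o(n)$.

For a good pair, apply Lemma~\ref{lem:BLR} to $\Ad\circ\sigma$ modulo $P^m$. The resulting homomorphism sends $\pi_{Q_1}(\omega)$ to $\Ad\omega$ for each $\omega\in\Omega$. So the adjoint action modulo $P^m$ factors through $\pi_{Q_1}$ on $\Gamma$, and by density on $U$. For almost all $P$, the group $\cG(\widehat R_P)$ acts non-trivially on $\fl/P\fl$, and its first congruence subgroup acts non-trivially on $\fl/P^2\fl$. For those $P$ we conclude that $P\mid Q_1$ and $m=1$. For the finitely many other primes, $m$ is bounded. So the good pairs have total weight at most $\deg Q_1+O(1)$, as required.

\medskip
By Claims~\ref{cl:sqfree} and~\ref{cl:end}, we have $|A^3|\geq|G_{Q_1}|\geq|G_Q|p^{-o(n)}$. Together with (b), this contradicts $\Delta(Q)\geq\theta n$.
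\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:pair}
For every algebraic pair, $\Gamma$ has a spectral gap in $U$.
\end{theorem}

\begin{proof}
Let $\mu$ be the uniform measure on $\Omega$. If there is no gap, then $\mu$ has an eigenvalue $1-o(1)$ in a sequence of non-trivial irreducible representations of $U$. Their exact levels $Q$ satisfy $n=\deg Q\to\infty$. For $X\subseteq G_Q$ put $\partial X=\sum_\omega|X\omega\setminus X|$. Call a non-empty set $X$ \textbf{$\delta$-F\o lner} if $\partial X\leq\delta|X|$.

\emph{Step 1: a sparse F\o lner set.} Let $\nu_l$ be the image of $\mu^{*l}$ in $G_Q$, and use norms for counting measure. Let $K\to\infty$ slowly enough. As in \cite{BG}, the Plancherel formula and Lemma~\ref{lem:quasirandom} give
$$\|\nu_l\|_2^2\geq p^{cn-o(n)}/|G_Q|\qquad(l\leq Kn).$$
Since $|G_Q|=p^{O(n)}$, some $l<Kn$ satisfies $\|\nu_{l+1}\|_2\geq(1-o(1))\|\nu_l\|_2$. By uniform convexity, $\nu_l/\|\nu_l\|_2$ is almost invariant under $\Omega$.

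Hence $w=\nu_l^2/\|\nu_l\|_2^2$ is almost invariant in $\ell^1$. The level sets $X_s=\{w>s\}$ thus satisfy $\int|X_s|\,ds=1$ and $\int\partial X_s\,ds=o(1)$. For $s_0=\|\nu_l\|_2^2/4$, the range $s\leq s_0$ contributes at most $\sum\sqrt{s_0w}=1/2$ to the first integral. So some $X_s$ with $s\geq s_0$ is $\delta_0$-F\o lner, with $\delta_0=o(1)$. Its size is at most $1/s_0\leq|G_Q|p^{-cn+o(n)}$.

\emph{Step 2: a minimal F\o lner set.} Let $m(\delta)$ be the least size of a $\delta$-F\o lner set. Choose a new integer $K\to\infty$ with $K^{K+1}\delta_0\to0$. For some $\delta=K^i\delta_0$ with $i<K$, the ratio $m(\delta)/m(K\delta)$ is at most $|G_Q|^{1/K}$, hence small. Let $X$ be $\delta$-F\o lner of size $m(\delta)$. We have
$$\sum_y|X\cap yX|=|X|^2,\qquad\sum_y\partial(X\cap yX)\leq2\delta|X|^2.$$
Let $Y$ be the set of $y$ for which $X\cap yX$ is $K\delta$-F\o lner. The first formula gives $|Y|\leq|X|^2/m(K\delta)\leq p^{o(n)}|X|$. By the second, $xx'^{-1}\in Y$ for all but $2|X|^2/K$ pairs in $X^2$.

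Apply Lemma~\ref{lem:BSG} with $X'=X^{-1}$ and with $\{1\}$ in place of $\Omega$. The resulting set $X_0$ has size $(1-o(1))|X|$, so it is $\varepsilon$-F\o lner with $\varepsilon=o(1)$. Take $\eta=\min\bigl(1/(2K_1),(1-\varepsilon)^{2n}/2\bigr)=p^{-o(n)}$, and put
$$A=\{g:|X_0g\cap X_0|\geq\eta|X_0|\}.$$

\emph{Step 3: conclusion.} The set $A$ satisfies (a) of Proposition~\ref{prop:approx} because $X_0$ is F\o lner. It satisfies (b), as well as $|A|\leq p^{o(n)}|X|$, by Lemma~\ref{lem:BSG}. Apply Jensen's inequality to the spectral measure of $1_{X_0}$. For $h\leq n$ it gives
$$(1-\varepsilon)^{2h}\leq\sum_g\nu_{2h}(g)\frac{|X_0g\cap X_0|}{|X_0|}\leq\eta+\nu_{2h}(A).$$
So $\nu_{2h}(A)\geq\eta$. The image of $\Gamma$ in each $G_j(F_j)$ is non-amenable, by the Tits alternative. By Kesten's theorem, the image of $\mu^{*2h}$ there has atoms of mass at most $p^{-c'h}$, with $c'>0$. This gives (c).

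Proposition~\ref{prop:approx} now says that $|G_Q|/|A|$ is small. But $|A|\leq p^{o(n)}m(\delta_0)\leq|G_Q|p^{-cn+o(n)}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (ii) fails. Passing to a normal core shows that $\overline\Gamma$ has an infinite virtually abelian quotient. The image of $\Gamma$ there is amenable. Its F\o lner sets embed in arbitrarily large finite quotients, so (i) fails.

Suppose that (iii) fails. Then $\Gamma\cap G$ has infinite image in $G/[G,G]$. Complete $F$ at a place outside $S$. This homomorphism extends continuously to the closure of $\Gamma\cap G$, which is open in $\overline\Gamma$. So (ii) fails.

Clearly (iii) implies (iv). Finally, assume (iv). We may replace $\Gamma$ by $\Gamma\cap G$, and enlarge $F$ so that the composition factors are absolutely irreducible. The Zariski closure of the semisimplification is then a connected reductive quotient of $G$ without characters. It is therefore semisimple, and $p$ is admissible for it. By Proposition~\ref{prop:pink} and Theorem~\ref{thm:pair}, the semisimplification has super-approximation. Theorem~\ref{thm:radical} yields (i).
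\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thin}]
Condition (iii) depends only on the Zariski closure. Expander graphs have logarithmic diameter, and $|\GL_N(R/Q)|\leq|R/Q|^{N^2}$.
\end{proof}

\subsection{Two examples}

\begin{ex}
Let $p\geq5$, and take finitely many block upper triangular matrices in $\GL_N(\Fp[t])$. Suppose that, in each diagonal block of size $d\geq2$, they generate a Zariski-dense subgroup of $\SL_d$. Blocks of size one have finite image automatically. The identity component of the Zariski closure then has no non-trivial character, so the group has super-approximation. No condition is imposed on the entries above the diagonal or on the relations between different blocks. In particular, this covers every finitely generated subgroup of $\Fp[t]^d\rtimes\SL_d(\Fp[t])$ with Zariski-dense linear part, including those that contain no non-trivial translation.
\end{ex}

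\begin{ex}
Condition (iii) does not imply (i) in dimension two. Let $R=\Fp[t^{\pm1},s]$, and let $\Gamma$ be generated by
$$\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$
Its Zariski closure is $\SL_2$, but its reduction modulo $s$ is infinite cyclic. So (i) and (ii) both fail. This is consistent with the conjecture of \cite{LSG}, which predicts that (i) and (ii) remain equivalent in every dimension.
\end{ex}

\begin{thebibliography}{99}\small

\bibitem{AE} M.~Ab\'ert and G.~Elek, Dynamical properties of profinite actions, \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem{BB} O.~Becker and E.~Breuillard, Uniform expansion in finite groups of Lie type, arXiv:2608.00755.

\bibitem{BCLR} M.~Ben-Or, D.~Coppersmith, M.~Luby and R.~Rubinfeld, Non-abelian homomorphism testing, and distributions close to their self-convolutions, \emph{Random Structures Algorithms} 32 (2008).

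\bibitem{BL} G.~Bergman and H.~W.~Lenstra, Subgroups close to normal subgroups, \emph{J. Algebra} 127 (1989).

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{BG} J.~Bourgain and A.~Gamburd, Uniform expansion bounds for Cayley graphs of $\SL_2(\Fp)$, \emph{Ann. of Math.} 167 (2008).

\bibitem{BKT} J.~Bourgain, N.~Katz and T.~Tao, A sum-product estimate in finite fields, and applications, \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem{BV} J.~Bourgain and P.~Varj\'u, Expansion in $\SL_d(\mathbf Z/q\mathbf Z)$, $q$ arbitrary, \emph{Invent. Math.} 188 (2012).

\bibitem{Br} H.~Bradford, Expansion, random walks and sieving in $\SL_2(\Fp[t])$, \emph{Israel J. Math.} 215 (2016).

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao, Approximate subgroups of linear groups, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem{CS} P.-E.~Caprace and T.~Stulemeijer, Totally disconnected locally compact groups with a linear open subgroup, \emph{Int. Math. Res. Not.} (2015).

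\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013).

\bibitem{Fa} I.~Farah, Approximate homomorphisms II: group homomorphisms, \emph{Combinatorica} 20 (2000).

\bibitem{Fl} H.~Flanders, On spaces of linear transformations with bounded rank, \emph{J. London Math. Soc.} 37 (1962).

\bibitem{Go} W.~T.~Gowers, Quasirandom groups, \emph{Combin. Probab. Comput.} 17 (2008).

\bibitem{GGMT} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.

\bibitem{HS} W.~He and N.~de Saxc\'e, Trou spectral dans les groupes simples, arXiv:2103.06679.

\bibitem{KP} D.~Kazhdan and A.~Polishchuk, Almost invariant subspaces and operators, preprint, 2021.

\bibitem{LS} V.~Landazuri and G.~Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974).

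\bibitem{LV} E.~Lindenstrauss and P.~Varj\'u, Spectral gap in the group of affine transformations over prime fields, \emph{Ann. Fac. Sci. Toulouse Math.} 25 (2016).

\bibitem{LSG} B.~Longo and A.~Salehi Golsefidy, Towards super-approximation in positive characteristic, arXiv:1908.07014.

\bibitem{Lu} A.~Lubotzky, Expander graphs in pure and applied mathematics, \emph{Bull. Amer. Math. Soc.} 49 (2012).

\bibitem{P98} R.~Pink, Compact subgroups of linear algebraic groups, \emph{J. Algebra} 206 (1998).

\bibitem{P00} R.~Pink, Strong approximation for Zariski dense subgroups over arbitrary global fields, \emph{Comment. Math. Helv.} 75 (2000).

\bibitem{PS} L.~Pyber and E.~Szab\'o, Growth in finite simple groups of Lie type, \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{Ro} L.~H.~Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem{Sa} L.~Sabatini, Cayley graphs of quasirandom groups, arXiv:2606.03801.

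\bibitem{SGV} A.~Salehi Golsefidy and P.~Varj\'u, Expansion in perfect groups, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem{Ta} T.~Tao, Product set estimates for non-commutative groups, \emph{Combinatorica} 28 (2008).

\bibitem{Va} P.~Varj\'u, Expansion in $\SL_d(\mathcal O_K/I)$, $I$ square-free, \emph{J. Eur. Math. Soc.} 14 (2012).

\end{thebibliography}

\end{document}
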